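\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Main}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}\newcommand{\bk}{\mathbf k}\newcommand{\Ot}{\widetilde O}
\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
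\newcommand{\sss}{\mathsf s}

\begin{document}
\title[Yang--Mills Theory at High Temperature]{Quantum Yang--Mills Theory at High Temperature:\\ The Plasmon Term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Feynman diagrams produce power series in the square of the coupling $g$. For four-dimensional Yang--Mills theory at positive temperature, it has been predicted since 1979 that the true expansion is not of this form: the pressure should contain a term of order $g^3$, obtained by summing infinitely many divergent diagrams. We prove this prediction for Wilson's $SU(N)$ lattice theory in infinite volume, for every $N\ge2$ and every fixed number of time slices. We show that (i) the pressure equals its one-loop and two-loop terms, plus the plasmon term with its predicted coefficient, up to an error $O(g^{3+1/40})$; (ii) the Polyakov loop has a corresponding $g^3$ term in every translation-invariant Gibbs state. Consequently no power series in $g^2$ is asymptotic to the Polyakov loop or to the plaquette, while resummed perturbation theory gives the correct answer at the first order where the two expansions differ.
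\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A gauge theory can be studied through its lattice regularization, which is a probability measure, or through Feynman diagrams, which give a formal series. Nguyen \cite{Ngu} asked how the two are related at small coupling, and examined the question in two dimensions, where the measure is exactly solvable. He found agreement for simple loops on the sphere, and a disagreement on the plane. Here we treat a four-dimensional theory in infinite volume. No exact solution is available, and the diagrams are expected to fail in a precise way.

Let $G=SU(N)$ with $N\ge 2$, put $n=N^2-1$, and give matrices the norm $|X|^2=\tr X^*X$. Fix an integer $\tau\ge1$, the inverse temperature in lattice units. A configuration assigns $U_\mu(x)\in G$ to each link of the torus $T=\Z/\tau\times\prod_{i=1}^3\Z/L_i$, where direction $0$ is time. Writing $U_p$ for the holonomy of a plaquette and $dU$ for normalized Haar measure, set
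\begin{equation}\label{eq:model}
S=\frac12\sum_p|1-U_p|^2,\qquad Z_T=\int e^{-S/g^2}dU,\qquad p(g)=\lim_{L_i\to\infty}\frac{\log Z_T}{|T|}.
\end{equation}
The function $p$ is the pressure. The Polyakov loop $\Omega_x$ is the holonomy around the time circle over a spatial site $x$.

The vacuum diagrams for $p$ are infrared divergent from three loops on, because the static electric field acquires a Debye mass of order $g$. Kapusta \cite{Kap} summed the most divergent diagrams and obtained a term of order $g^3$, the \emph{plasmon term}; see \cite{EKK} for the lattice setting. This resummation underlies the weak-coupling theory of the quark--gluon plasma \cite{GPY,BN}, which has recently been carried to order $g^6$ \cite{K+,CGL}. These computations are formal, and they leave open the following

\medskip
\noindent\textbf{Question:} \emph{Is the resummed expansion, with its odd power of the coupling, the asymptotic expansion of the exact theory in infinite volume?}
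\medskip

We answer this through the order of the plasmon term. For a momentum $k=(k_0,\bk)$ write $\hat k^2=\sum_\mu4\sin^2(k_\mu/2)$, and define $\hat\bk^2$ likewise. Put
\[
\int_{\bk}=\int_{[-\pi,\pi]^3}\frac{d^3\bk}{(2\pi)^3},\qquad \int_k=\frac1\tau\sum_{k_0\in2\pi\Z/\tau\bmod 2\pi}\int_\bk,\qquad 4\sinh^2\frac{E_\bk}2=\hat\bk^2 .
\]
The one-loop pressure and the Debye mass $gm$ are given by
\begin{equation}\label{eq:p0}
p_0(g)=3\log\frac{(2\pi g^2)^{n/2}}{\vol G}-n\int_k\log\hat k^2,\qquad m^2=N\tau\int_\bk\frac1{\sinh^2(\tau E_\bk/2)} .
\end{equation}
Let $p_2$ be the sum of the two-loop vacuum diagrams in Landau gauge. It is a convergent integral, defined in Section \ref{sec:high}.

\begin{Main}\label{thm1}
For all $N\ge2$ and $\tau\ge1$, as $g\to0$,
\[
p(g)=p_0(g)+p_2\,g^2+\frac{(N^2-1)\,m^3}{12\pi\tau}\,g^3+O(g^{3+1/40}).
\]
\end{Main}

The conventional coupling is $g_0^2=2g^2$, and $\tau^2m^2\to2N/3$ as $\tau\to\infty$. Thus the coefficient is the lattice form of Kapusta's, with the familiar squared Debye mass $Ng_0^2/3\tau^2$. For Wilson loops we obtain the following.

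\begin{Main}\label{thm2}
For each $g$, let $\langle\cdot\rangle$ be any translation-invariant Gibbs state.
\begin{enumerate}
\item[(i)] With $C_3=\int_\bk\hat\bk^{-2}$,
\[
\frac{\langle|\tr\Omega_x|^2\rangle}{N^2}=1-\frac{(N^2-1)\tau}{N}\Big(C_3\,g^2-\frac{m}{4\pi}\,g^3\Big)+O(g^{3+1/80}).
\]
\item[(ii)] The plaquette expectation $\langle\operatorname{Re}\tr U_p\rangle$, averaged over the six orientations, is not of the form $a_0+a_1g^2+a_2g^4+o(g^5)$.
\end{enumerate}
\end{Main}

The $g^3$ term in (i) was predicted by Gava and Jengo \cite{GJ}. Theorem \ref{thm2} shows that the consistency condition studied in \cite{Ngu}, that exact expectations be asymptotic to a series in $g^2$, fails for these loops whatever gauge is used to generate the series. Both theorems hold at fixed lattice cutoff. They make no claim about the continuum limit.

The closest rigorous result known to us is Chatterjee's computation of the leading term of the zero-temperature free energy, with error $o(1)$ \cite{Cha}. Borgs and Seiler \cite{BS} proved deconfinement in the present model, and Ba{\l}aban's ultraviolet stability theorems (see \cite{Bal}) give much deeper control of short distances. For abelian systems, Kennedy \cite{Ken} justified the Debye--H\"uckel term of the classical Coulomb gas. We know of no earlier proof of the plasmon term in a nonabelian gauge theory.

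The difficulty is that the plasmon term is produced at distances of order $1/g$. At this scale the area-law estimate for Wilson loops no longer keeps holonomies near the identity, and the gauge-fixed action is no longer evidently convex. We pass this scale in two steps. First, reflection positivity reduces $p$ to partition functions on tori of side $L$, restricted to good configurations, with an error of order $L^{-3}$ and no surface term. It also converts bounds on small Wilson loops into bounds on large ones. Second, on such tori we integrate out the high momenta, for which the action is convex, and show that the remaining low momenta are Gaussian, with the Debye mass. The two steps are iterated finitely many times until $L$ reaches $g^{-9/8}$.

Several ingredients adapt known ideas. The lower bound in Lemma \ref{lem:tori} is a transfer-matrix ratio bound of the kind used in \cite{CW}. Lemma \ref{lem:CV} is a Carne--Varopoulos inequality \cite{Car}, and Corollary \ref{cor:loops} is a tail version of Seiler's bound \cite{Sei}. The dyadic gauge follows Chevyrev's two-dimensional construction \cite{Che}. The treatment of high momenta uses the variational method of \cite{BD,BG}.

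Section \ref{sec:measure} contains the consequences of reflection positivity. Section \ref{sec:pert} carries out perturbation theory, with error bounds, on a torus. Section \ref{sec:exact} combines the two and proves the theorems. We close with open questions and an appendix on Gaussian integrals.

\section{The Thermal Yang--Mills Measure}\label{sec:measure}

To treat both theorems at once, we multiply the weight in \eqref{eq:model} by $e^{-\kappa\cL}$, where
\[
\cL=\sum_{x}\ell(\Omega_x),\qquad \ell(\Omega)=1-N^{-2}|\tr\Omega|^2,\qquad m_\kappa^2=m^2+2\kappa\tau/N .
\]
All estimates are uniform in $|\kappa|\le\kappa_0$, a small constant depending on $N,\tau$. The weight is invariant under gauge transformations. It is also invariant under \emph{center transformations}, which multiply all links $U_\mu(x)$ with a given value of $x_\mu$ by an element of the center $Z(G)$.

Throughout, $g$ is small and all lengths in estimates are at most a power of $1/g$. We write $X\ll Y$ if $X\le Cg^\epsilon Y$ for a fixed $\epsilon>0$. We write $X\lesssim Y$ or $X=\Ot(Y)$ if $|X|\le C\log^C(1/g)\,Y$. Constants may depend on $N$, $\tau$ and the fixed exponents. An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(g^D)$ for every $D$. Finally, $X\prec Y$ means that $X\le g^{-\epsilon}Y$ w.h.p.\ for every $\epsilon>0$.

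Let $\PP$ be a limit point of the measures on tori with $L_i=2^j$, $j\to\infty$. Local densities are bounded uniformly in $j$, so we may assume convergence on all bounded local functions. The state $\PP$ is gauge, translation and reflection invariant. It is reflection positive for the planes $x_i\in\Z$, $i=1,2,3$ \cite{OS}.

\subsection{Reduction to small tori}
Let $L$ be a power of two and let $Q=\Z/\tau\times[0,L]^3$. Its translates by $L\Z^3$ are \emph{blocks}. Let $F\ge0$ be a bounded function of the links in $Q$, and let $T$ have sides divisible by $2L$. We write $Z_T[F]$ for the partition function with a copy of $F$ inserted in every block, neighboring copies being mirror images. Events are identified with their indicators.

\begin{Lemma}\label{lem:tori}
\begin{enumerate}
\item[(i)] If $T$ has all sides $2L$, then $(\E F)^8\le e^{-p|T|}Z_T[F]$.
\item[(ii)] Suppose $F\le1$ and $|\log Z_T[F]-p_*|T||\le\cE$ for the eight tori with sides in $\{2L,4L\}$. Then $p\ge p_*-\cE/L^3$.
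\end{enumerate}
\end{Lemma}

\begin{proof}
Fix a direction $i$. Integrating over a slab of thickness $L$ defines a Hilbert--Schmidt operator $B$ on functions of the links in a plane, and the next slab gives $B^*$. Hence $Z_T[F]=\Tr(BB^*)^q$ with $L_i=2Lq$. If $z(q)$ is the logarithm of this trace, positivity of $BB^*$ gives
\begin{equation}\label{eq:sandwich}
q\,(z(2)-z(1))\le z(q)\le q\,z(1).
\end{equation}
On a torus $T'$ with sides $2Lq$, the chessboard estimate \cite{FILS} bounds the expectation of $F$ by $(Z_{T'}[F]/Z_{T'})^{1/8q^3}$. The upper bound in \eqref{eq:sandwich}, used in each direction, gives $Z_{T'}[F]\le Z_T[F]^{q^3}$. Letting $q\to\infty$ proves (i).

The function $\log Z_T[F]-p_*|T|$ also satisfies \eqref{eq:sandwich} in each direction. Three applications bound its absolute value on $T'$ by $8q^3\cE$. Since $Z_{T'}\ge Z_{T'}[F]$, this proves (ii).
\end{proof}

Restricting all links to within $g$ of the identity shows $p\ge-C\log(1/g)$. So (i) with $L=1$ gives $\PP(|1-U_p|>t)\le g^{-C}e^{-t^2/16g^2}$, and
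\begin{equation}\label{eq:plaq}
|1-U_p|\prec g .
\end{equation}

\subsection{Large loops from small ones}

\begin{Lemma}\label{lem:CV}
Let $(Y_j)_{j\in\Z}$ be a stationary process which is invariant and reflection positive under $j\mapsto-j$. Let $H$ be a bounded real function and $H_j=H(Y_j)$. Then for $t>0$,
\[
\PP\Big(H_q-H_0\ge t,\ \max_{0\le j<q}|H_{j+1}-H_j|\le b\Big)\le e^{-t^2/4qb^2}.
\]
\end{Lemma}

\begin{proof}
Give bounded functions of $(Y_j)_{j\ge0}$ the semi-inner product $\langle F,F'\rangle=\E[\overline{F^\vee}F']$, where $\vee$ is the reflection. For bounded $\chi$ put $\mathsf T_\chi F=\chi(Y_0,Y_1)F(Y_1,Y_2,\dots)$. The adjoint is $\mathsf T_{\chi^*}$, where $\chi^*(y,y')=\overline{\chi(y',y)}$. Repeated use of the Schwarz inequality gives
\[
\|\mathsf T_\chi F\|\le\|F\|^{1-2^{-j}}\|(\mathsf T_\chi^*\mathsf T_\chi)^{2^{j-1}}F\|^{2^{-j}}.
\]
Letting $j\to\infty$ yields $\|\mathsf T_\chi\|\le\|\chi\|_\infty$.

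Take $\chi=e^{\lambda D}1_{|D|\le b}$ with $D=H(y')-H(y)$. The Hermitian and anti-Hermitian parts of $\mathsf T_\chi$ have norms at most $\cosh\lambda b$ and $\sinh\lambda b$. So its numerical radius is at most $(\cosh2\lambda b)^{1/2}\le e^{\lambda^2b^2}$. The numerical radius of a $q$th power is at most the $q$th power of the numerical radius \cite{Pea}. The probability is therefore at most $e^{-\lambda t}\langle1,\mathsf T_\chi^q1\rangle\le e^{-\lambda t+q\lambda^2b^2}$. Take $\lambda=t/2qb^2$.
\end{proof}

By a \emph{rectangle} we mean an axis-parallel lattice rectangle whose temporal side, if it has one, has length at most $\tau$. Put $w(\gamma)=|1-U_\gamma|$. This quantity is subadditive under cutting a rectangle into pieces. We write $w(s,t)$ for an $s\times t$ rectangle whose side $s$ is spatial.

\begin{Corollary}\label{cor:loops}
If $w(r,t)\prec b$ with $b$ deterministic, then $w(qr,t)\prec\sqrt q\,b$. In particular $w(s,t)\prec g\sqrt{st}$.
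\end{Corollary}

\begin{proof}
Let the first side point in direction $i$. Pass to the gauge in which $U_i=1$ and the links in the plane $x_i=0$ are unchanged. Let $Y_j\in G$ be the holonomy along the side of length $t$, translated by $jr$ in direction $i$. Changing the base plane amounts to a gauge transformation independent of $x_i$, so $(Y_j)$ is stationary by gauge invariance. It is reflection invariant and positive, and $|Y_q-Y_0|=w(qr,t)$. Apply Lemma \ref{lem:CV} to the real and imaginary parts of the matrix entries. The last claim follows from \eqref{eq:plaq} by applying this along each spatial side, and subadditivity along a temporal one.
\end{proof}

\section{Perturbation Theory}\label{sec:pert}

We now compute the partition function of a torus on which Wilson loops are known to be small. Besides rectangles we need loops that average the Polyakov loop. A \emph{helix} of size $s$ starts at time $0$ and winds once around the time circle over each of $s$ consecutive sites on a spatial line, then returns along that line. For a helix put $w(\gamma)=\dist(U_\gamma,Z(G))$. The size of a rectangle is the sum of its two side lengths. In all cases $w$ is invariant under gauge and center transformations.

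\begin{Definition}
Let $L,r$ be powers of two, let $\rho,\Lambda>0$, and put $\rho'=\rho/\sqrt r$. These parameters are \emph{admissible} if
\begin{equation}\label{eq:adm}
g\ll\rho\ll\Lambda,\qquad \rho'\ll L^{-1}\ll\Lambda\ll r^{-3/2},\qquad L\rho\ge1\ \text{ if }r>1 .
\end{equation}
Put $\varphi(s)=\rho\sqrt s+\rho's$. The \emph{good event} $\cG$ is that $w(\gamma)\le\varphi(s)$ for every rectangle in $Q$ and every helix in $Q$ of size at most $r$, where $s$ is the size of $\gamma$.
\end{Definition}

Note that \eqref{eq:adm} implies $L\le g^{-4/3}$. A momentum is \emph{low} if $k_0=0$ and $\bk\in[-\Lambda,\Lambda]^3$, and \emph{high} otherwise. Let $c(\Lambda)$ be the two-loop constant with high momenta only, defined after \eqref{eq:cT}, and set
\begin{gather*}
p_\Lambda=p_0(g)-c(\Lambda)g^2-\frac n{2\tau}\int_{\bk\ \mathrm{low}}\log\Big(1+\frac{g^2m_\kappa^2}{\hat\bk^2}\Big),\\
\cN=(L\Lambda)^3,\qquad\delta=L\rho'+(L\Lambda)^{-1}+(\rho/\Lambda)^4\ll1 .
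\end{gather*}
The goal of this section is the following.

\begin{Theorem}\label{thm:torus}
Let the parameters be admissible and let $T$ have sides in $\{2L,4L\}$.
\begin{enumerate}
\item[(i)] $\log Z_T[\cG]=p_\Lambda|T|+\Ot(\delta\cN)$.
\item[(ii)] Let $r=1$, and let $\gamma$ be any rectangle or helix in $Q$, of size $s$. The configurations with $w(\gamma)\ge\cN(g\sqrt s+sL^{-3/2}+s^2L^{-2})$ contribute at most $\exp(p_\Lambda|T|-\cN^{3/2})$ to $Z_T[\cG]$.
\end{enumerate}
\end{Theorem}

\subsection{Construction of gauges}
We write $U=e^A$, let $\nabla$ and $d$ be the forward difference and the lattice exterior derivative, and let $\Delta=d^*d$ on functions. The $\ell^p$ norms use counting measure. Let $K$ be the average over a spatial cube of side $r$ and over the time circle, and put
\[
\|a\|_*=\max\big(\|a\|_\infty/\rho,\ \|Ka\|_\infty/\rho'\big).
\]
Since $|K(fa)-fKa|\le Cr\|\nabla f\|_\infty\|a\|_\infty$, we have
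\begin{equation}\label{eq:mult}
\|fa\|_*\le C\big(\|f\|_\infty+r^{3/2}\|\nabla f\|_\infty\big)\|a\|_* .
\end{equation}
The holonomies around the spatial circles of $T$ need not be small. They are carried by the set $\mathcal T$ of constant fields $\theta$ with $\theta_0=0$ and $\|\ad\theta_i\|\le2\pi(1-1/N)/L_i$.

\begin{Lemma}\label{lem:dyadic}
If $\cG$ holds in every block, then after center and gauge transformations $U=e^{\theta+a}$ with $\theta\in\mathcal T$ and $\|a\|_*\lesssim1$.
\end{Lemma}

\begin{proof}
Cutting along blocks shows $w\le C\varphi(s)$ for every rectangle in $T$. Neighboring Polyakov loops are conjugate up to $O(\rho)$, so all are near the same central element. We may assume that it is $1$.

Work first at time $0$. Let $H_i$ be the holonomies along the three axes through the origin. Then $|[H_i,H_j]|\le C\varphi(L)\le C\rho'L$. The spectrum of $H_i$ has a gap of length at least $2\pi/N$. So after a center transformation $H_i=e^{L_i\theta_i}$ with $\theta\in\mathcal T$. On the spectrum of $H_i$ this logarithm is Lipschitz, whence $|[\theta_i,\theta_j]|\le C\rho'/L$.

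For dyadic $s$, let $\alpha_s$ be the maximum of $|\log U-s\theta_i|$ over the links of the lattice $s\Z^3$. Start with $s_0=cL$, where $c$ is a small constant. On this lattice $U$ and $e^{s_0\theta}$ have the same axis holonomies, and both have plaquettes within $C\rho'L$ of $1$. Choosing a gauge in which they agree on a maximal tree gives $\alpha_{s_0}\le C\rho'L$.

Now halve the spacing, one direction $i$ at a time. At the midpoint of each link $e^X$ in direction $i$, choose the gauge so that both halves are $e^{X/2}$. A new transverse link $e^Y$ joins the midpoints of two links $e^{X_1},e^{X_2}$ and lies between two old links $e^{Y_-},e^{Y_+}$. Up to $O(\varphi(s))$ it equals both $e^{-X_1/2}e^{Y_-}e^{X_2/2}$ and $e^{X_1/2}e^{Y_+}e^{-X_2/2}$. Averaging the logarithms gives $Y=\frac12(Y_-+Y_+)$, up to $O(\varphi(s))$ and commutators. The commutators are $O(s^2\rho'/L+(s/L+\alpha_s)\alpha_s)$. After all three directions,
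\[
\alpha_{s/2}\le\big(\tfrac12+Cs/L+C\alpha_s\big)\alpha_s+C\varphi(s).
\]
Since $\varphi(L)\ll1$, induction gives $\alpha_s\le Cs\sum_{s'\ge s}\varphi(s')/s'\lesssim\varphi(s)$. Extend the gauge in time by setting all temporal links but the last equal to $1$. Then $\|a\|_\infty\lesssim\rho$, which finishes the case $r=1$.

If $r>1$ then $\|A\|_\infty\lesssim\rho$. Holonomies along paths of length $O(r)$ equal $1+\sum A$ up to $\Ot(r^2\rho^2)$, and $r^2\rho^2\le r\rho'$. So the sum of $a$ is $\Ot(r\rho')$ around every rectangle with sides at most $r$, around every helix of size at most $r$, and along every time-$0$ link of $s\Z^3$ with $s\le r$. The helices give $\|Ka_0\|_\infty\lesssim\rho'$.

Binary expansion joins any site to $r\Z^3$ by $O(\log r)$ dyadic links. Hence a straight time-$0$ segment of length $r$ differs from a link of $r\Z^3$ by $O(\log r)$ such links and rectangles, and the sum of $a$ along it is $\Ot(r\rho')$. Temporal rectangles extend this to all times. Thus $\|Ka_i\|_\infty\lesssim\rho'$.
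\end{proof}

We next pass to Landau gauge, $d^*A=0$. Write $A^\omega_\mu(x)=\log(e^{-\omega(x)}e^{A_\mu(x)}e^{\omega(x+e_\mu)})$. Its derivative at $\omega=0$ is
\[
D_A\omega=\psi(\ad A)\nabla\omega+[A,\omega],\qquad\psi(z)=z/(1-e^{-z}).
\]
For a suitable power $R$ of $\log(1/g)$ and a small constant $c$, define
\begin{align*}
\cD&=\{A\in\ker d^*:\ \|A-\theta\|_*\le R\text{ for some }\theta\in\mathcal T\},\\
\cD_0&=\Big\{A\in\ker d^*:\ \Big|\sum_{x\in\Sigma}A_\mu(x)\Big|\le c\rho\sqrt{|\Sigma|}\ \text{ for all }\mu,\Sigma\Big\},
\end{align*}
where $\Sigma$ runs over straight spatial segments of at most $r$ sites.

\begin{Lemma}\label{lem:landau}
\begin{enumerate}
\item[(i)] If $\cG$ holds in every block, then after center and gauge transformations $U=e^A$ with $A\in\cD$.
\item[(ii)] If $A\in\cD_0$, then $\cG$ holds in every block. A gauge transformation between two elements of $\cD_0$ is constant.
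\end{enumerate}
\end{Lemma}

\begin{proof}
Write $\ad\theta_\mu=i\alpha_\mu$. The symbol of $M=d^*D_\theta$ is
\[
\sum_\mu4\sin\frac{k_\mu}2\,\sin\frac{k_\mu+\alpha_\mu}2\;\frac{\alpha_\mu/2}{\sin(\alpha_\mu/2)} .
\]
On $T$, either $k_\mu=0$ or $\|\alpha_\mu\|\le(1-1/N)|k_\mu|$, so the symbol is at least $c\hat k^2$. The symbol of $dM^{-1}d^*$ is therefore bounded, and it obeys the usual derivative bounds of order zero for $|k|\ge C/L$. A dyadic decomposition shows that this operator has norm $\Ot(1)$ on $\ell^\infty$. It commutes with $K$, so the same holds for $\|\cdot\|_*$.

Take $A=\theta+a$ from Lemma \ref{lem:dyadic} and put $\Phi(\omega)=A^\omega-A-D_\theta\omega$. Then
\begin{multline*}
\Phi(\omega)=(e^{-\ad\omega}-1)a+(e^{-\ad\omega}-1+\ad\omega)\theta\\
+\big(\psi(\ad\omega)^{-1}-1\big)\nabla\omega+O\big(|\nabla\omega|(|A|+|\nabla\omega|)\big).
\end{multline*}
Let $\omega$ be complex, of mean zero, with $\|d\omega\|_*\lesssim1$. Then $\|\omega\|_\infty\lesssim r\rho+L\rho'\lesssim L\rho'$, and \eqref{eq:mult} gives
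\[
\|\Phi(\omega)\|_*\lesssim L\rho'+r^{3/2}\rho+\sqrt r/L\ll1 .
\]
By Cauchy's estimate, $\omega\mapsto-M^{-1}d^*(a+\Phi(\omega))$ is a contraction of a ball $\|d\omega\|_*\le\Ot(1)$. Its fixed point is real and gives $A^\omega\in\cD$. This proves (i).

For $A\in\cD_0$, the holonomy along a spatial segment of length $s\le r$ is within $c\rho\sqrt s+(c\rho s)^2\le2c\rho\sqrt s$ of $1$. Longer segments are then within $2c\varphi(s)$ of $1$. Helices are treated like short segments. So $\cG$ holds if $c$ is small.

Finally, let $u$ carry $A\in\cD_0$ to $A'\in\cD_0$. Both have $\|\cdot\|_*\le1$, and $du=uA'-Au+O(\rho^2)$. By \eqref{eq:mult}, $\|du\|_*\le C$, so the oscillation of $u$ is $\ll1$. Hence $u=e^\omega u_0$ with $u_0$ constant, $\omega$ of mean zero and $\|d\omega\|_*\le C$. Both $\omega$ and $0$ are fixed points of the contraction with $\theta=0$. Thus $\omega=0$.
\end{proof}

\subsection{The Faddeev--Popov determinant}
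Let $\pi_l,\pi_h$ project onto low and high momenta. They have norm $\Ot(1)$ on $\ell^\infty$. For $A\in\cD$ we have $\|\pi_l(1-K)A\|_\infty\lesssim r\Lambda\rho\le\rho'$, so
\begin{equation}\label{eq:lowpart}
\|\pi_lA-\theta\|_\infty\lesssim\rho'.
\end{equation}
Fix $\sigma=\Ot(\rho+1/L)\ll\Lambda$, with $\sigma\ge\rho$, such that $\|A\|_\infty$ and $\|\pi_lA\|_\infty$ are at most $\sigma/4$ on $\cD$. Let $\|\cdot\|_{(q)}$ be the Schatten norm and $\sss_q=\|\Delta^{-1/2}\pi_h\|_{(q)}$. Then
\begin{equation}\label{eq:schatten}
\sss_2^2\le C|T|,\qquad\sss_3^3\lesssim|T|,\qquad\sss_4^4\le C|T|/\Lambda,\qquad\sss_\infty\le C/\Lambda .
\end{equation}
On functions of mean zero define
\[
Y=\Delta^{-1/2}d^*D_A\Delta^{-1/2}-1=\Delta^{-1/2}d^*\big[(\psi(\ad A)-1)d+\ad A\big]\Delta^{-1/2}.
\]
Its high block satisfies $\|Y_{hh}\|_{(q)}\le C\|A\|_\infty\sss_q$. Let $J(A)$ be the Jacobian of $A\mapsto e^A$, and put
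\begin{gather*}
W(A)=\kappa\cL-\log J(A)-\log\det(1+Y_{hh}),\\
\mathcal Z_{\cD}[\Psi]=(\vol G)^{-3|T|}({\det}'\Delta)^{1/2}\int_{\cD}\Psi\,e^{-S/g^2-W}dA .
\end{gather*}

\begin{Lemma}\label{lem:FP}
Let $\Psi\ge0$ be gauge and center invariant. Inserting $\Psi$ in $Z_T[\cG]$ gives at most $e^{\Ot(\delta\cN)}\mathcal Z_\cD[\Psi]$. Moreover $Z_T[\cG]\ge e^{-\Ot(\delta\cN)}\mathcal Z_{\cD_0}[1]$.
\end{Lemma}

\begin{proof}
Apply the area formula to the map that sends $A\in\ker d^*$ and a based gauge transformation to the transform of $e^A$. Its Jacobian is $|T|^{-n/2}J(A)({\det}'\Delta)^{1/2}|\det(1+Y)|$. By Lemma \ref{lem:landau}, the image of $\cD$ covers the good configurations up to $N^4$ center transformations. On $\cD_0$ the map is injective, with good image. Powers of $g$ are absorbed because $\delta\cN\ge(L\Lambda)^2\gg1$. It remains to estimate
\[
\frac{\det(1+Y)}{\det(1+Y_{hh})}=\det(1+X),\qquad X=Y_{ll}-Y_{lh}(1+Y_{hh})^{-1}Y_{hl}.
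\]
Let $b\ge\rho'$ bound $\|KA\|_\infty$. We may take $b\lesssim1/L$ on $\cD$ and $b=\rho'$ on $\cD_0$. Write $A=KA+\sum_\mu\nabla_\mu B_\mu$ with $\|B\|_\infty\lesssim r\rho$. By the Leibniz rule,
\[
\|\pi_l[A,\omega]\|_2\lesssim b\|\omega\|_2+r\rho(\Lambda\|\omega\|_2+\|d\omega\|_2).
\]
Since $r\rho\Lambda\le b$ and $\|A\|_\infty\lesssim b/\Lambda$, this gives $\|\pi_lYf\|_2\lesssim b(\|\Delta^{-1/2}f\|_2+\Lambda^{-1}\|f\|_2)$. Also $\|Yf\|_2\le C\sigma\|\Delta^{-1/2}f\|_2$. Thus $X$ is $\Delta^{-1/2}\pi_l$ followed by an operator of norm $\Ot(b)$, and
\[
\|X\|_{(1)}\lesssim b\Lambda^2|T|\lesssim\delta\cN .
\]
This bounds $|\det(1+X)|$ from above. On $\cD_0$ we also have $\|X\|\lesssim\rho'L\ll1$, which bounds it from below.
\end{proof}

The function $W$ is analytic on a complex ball $\|A\|_\infty\le c\Lambda$, and is invariant under translations and under $G$. Since $\g$ has no invariant vector, \emph{every $G$-invariant linear functional of a field vanishes}. We use this repeatedly. In particular the Taylor series of $W$ is $W_2+W_3+\cdots$. On the ball,
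\begin{equation}\label{eq:W}
|W-W_2|\lesssim\Lambda^3|T|,\qquad|W''(A)[a,a']|\le C\|a\|_2\|a'\|_2 .
\end{equation}
For the first bound, $\Tr Y_{hh}$, $\Tr Y_{hh}^2$, $\log J$ and $\cL$ are $O(|T|)$ on a ball of fixed radius, and the rest of the logarithm is $O(\|Y_{hh}\|_{(3)}^3)$. For the second, use $\|Y_{hh}'[a]\|_{(2)}\le C\|a\|_2$ and $\|Y_{hh}''[a,a']\|_{(1)}\le C\|a\|_2\|a'\|_2$. These hold because multiplication by $a$, composed with a Fourier multiplier, has Hilbert--Schmidt norm at most $C\|a\|_2$ times the root mean square of the symbol.

\subsection{Integration of the high momenta}\label{sec:high}
Write $S=S_2+S_3+\cdots$ and $|A|_\cH=\|\nabla A\|_2/g$. On $\ker d^*$,
\[
g^{-2}S+W=\tfrac12|A|_\cH^2+V,\qquad V=P+I,\qquad P=g^{-2}S_3,\quad I=g^{-2}S_{\ge4}+W .
\]
Let $\cH$ be the space of high fields in $\ker d^*$ with this norm, and let $\mu_0$ be its standard Gaussian measure. Gradients $D$ and Hessians are taken in $\cH$. The inclusion $\iota:\cH\to\ell^2$ has $\|\iota\|_{(q)}\le Cg\sss_q$.

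The form $S_3$ pairs $dA$ with a local quadratic expression. By summation by parts, its polarization can be written with the difference operator removed from any one chosen argument. Hence
\begin{equation}\label{eq:P}
\|P''(A)\|_{(q)}\le C\|A\|_\infty\sss_q,\qquad\|P''(A)\|_{(2)}\le C\|A\|_2 ,
\end{equation}
and $|P''(A)a|_\cH\le C\|A\|_\infty\|a\|_2/g$ for low $a$. Next, $I''=g^{-2}\iota^*\mathsf q\,\iota$, where $\mathsf q=S_{\ge4}''+g^2W''$ acts on $\ell^2$. By \eqref{eq:W} and Cauchy's estimate, on the ball $\|A\|_\infty\le\sigma$,
\begin{equation}\label{eq:I}
\begin{gathered}
\|\mathsf q(A)\|\le C\sigma^2,\qquad\|\mathsf q(A)-\mathsf q(A')\|\le C\sigma\|A-A'\|_\infty,\\
\|\mathsf q(A)-\mathsf q(-A)\|\le C\sigma^3/\Lambda .
\end{gathered}
\end{equation}
In particular $\|V''\|_{(q)}\le C\sigma\sss_q$ and $\|V''\|\ll1$ there. Since $\sigma\ll\Lambda$, we may replace $I$ by a Taylor polynomial of fixed large degree. This changes it by at most $1$ on the ball and preserves these bounds.

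For $h$ distributed according to $\mu_0$, define $c_T$ by
\begin{equation}\label{eq:cT}
c_T\,g^2|T|=\E\big[g^{-2}S_4(h)+W_2(h)\big]-\tfrac12\Var P(h).
\end{equation}
This is the sum of the two-loop vacuum diagrams, including the ghost and measure terms, with all lines high. Let $c(\Lambda)$ be the same expression with momentum sums replaced by integrals, and put $p_2=-c(0)$.

The cubic vertices vanish at zero momentum. So the integrands are bounded by $C|k|^{-2}|k'|^{-2}$, where $k,k'$ are the two smallest momenta, and a derivative costs the reciprocal of the smallest. Hence they are integrable and have total variation $\Ot(1)$, including the jumps at the cutoff. Therefore
\begin{equation}\label{eq:riemann}
|c_T-c(\Lambda)|\lesssim1/L,\qquad\lim_{\Lambda\to0}c(\Lambda)=-p_2 .
\end{equation}

Fix a low field $\beta\in\ker d^*$ with $B=\|\beta\|_\infty\le\sigma/4$ and $B\lesssim1/L$. We apply Lemma \ref{lem:var} to $V(\beta+\cdot)$ and $P(\beta+\cdot)$. Let $h_t$ be Brownian motion in $\cH$ and $A=\beta+h_1$. Since $DP$ is quadratic and $\E DP(h_t)=0$ by $G$-invariance, the objects of that lemma are
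\[
u=-\int_0^1DP(\beta+h_t)\,dt,\qquad\cJ=\E V(A+u)+\tfrac12\Var P(A),
\]
and $\cR=\cR_1$, where $\cR_\lambda=DV(A+\lambda u)-DP(A)$. Put $\bar u=\E u=-DP(\beta)$. Let $\frac12\Pi(\beta)$ be the quadratic Taylor term of the one-loop action
\[
\Gamma(\beta)=W(\beta)+\tfrac12\log{\det}_\cH\big(g^{-2}S''(\beta)\big).
\]

\begin{Proposition}\label{prop:high}
With $\cE=\delta(\cN+|\beta|_\cH^2)$, we have $|\bar u|_\cH^2+\E|\cR|_\cH^2\lesssim\cE$ and
\[
\cJ=g^{-2}(S-S_2)(\beta)+\tfrac12\Pi(\beta)+c_T\,g^2|T|+\Ot(\cE).
\]
\end{Proposition}

\begin{proof}
We shall use that $\sigma^4|T|/\Lambda$ and $\sigma^2B|T|$ are $\Ot(\delta\cN)$, and that $B/\Lambda$ and $(\sigma/\Lambda)^4$ are $\Ot(\delta)$. All random quantities are polynomials of bounded degree with moments at most powers of $1/g$. So we may work on events of high probability when estimating expectations.

\smallskip\noindent\underline{Step (i): the size of $u$.}
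Placing the difference operator in $S_3$ on the factors $\beta$ gives
\begin{equation}\label{eq:ubar}
|\bar u|_\cH\le C(B/\Lambda)|\beta|_\cH,\qquad\|\bar u\|_\infty\lesssim B^2/\Lambda .
\end{equation}
The second bound uses $\|\nabla\beta\|_\infty\le C\Lambda B$, and that the high propagator $\Delta^{-1}\pi_h$ on $\ker d^*$ has $\ell^\infty$ norm $\Ot(\Lambda^{-2})$. Next, $\Var h_1(x)\le Cg^2$, so $\sup_t\|h_t\|_\infty\lesssim g$ w.h.p. The Malliavin derivative of $u$ is
\[
\partial_tu=-\int_t^1P''(\beta+h_{t'})\,dt',\qquad\|\partial_tu\|_{(q)}\le C\sigma\sss_q .
\]
By \eqref{eq:CO}, every linear functional $f$ satisfies
\begin{equation}\label{eq:varu}
\Var f(u)\le C(\sigma/\Lambda)^2\Var f(h_1).
\end{equation}
Hypercontractivity gives $\|u\|_\infty\lesssim\sigma^2/\Lambda$ w.h.p., so $A+\lambda u$ stays in the ball of radius $\sigma$. Also $\E\|u-\bar u\|_2^2\le\int\E\|\iota\,\partial_tu\|_{(2)}^2dt\le Cg^2\sigma^2\sss_4^4$, so $\E\|u\|_2^2\lesssim\cE$.

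\smallskip\noindent\underline{Step (ii): the residual.}
Since $P''$ is linear,
\begin{equation}\label{eq:dR}
\partial_t\cR_\lambda=I''(A+\lambda u)+\lambda P''(u)+\lambda V''(A+\lambda u)\,\partial_tu .
\end{equation}
The first and third terms have Hilbert--Schmidt norm at most $C\sigma^2\sss_4^2$, and the second at most $C\|u\|_2$. Hence $\E|\cR_\lambda-\E\cR_\lambda|_\cH^2\lesssim\cE$.

Let $\mathcal M(\beta)=\E\cR_\lambda$. The derivative of $\cR_\lambda$ in a low direction $a$ is
\[
I''a+\lambda P''(u)a-\lambda V''\int_0^1P''(\beta+h_t)a\,dt,
\]
and each term has norm $\Ot(\sigma^2\|a\|_2/g\Lambda)$. Since $\mathcal M$ commutes with translations, comparing $\beta$ with its unit translates gives $|\nabla_\mu\mathcal M|_\cH\lesssim\sigma^2|\beta|_\cH/\Lambda$. As $\mathcal M$ is high,
\begin{equation}\label{eq:M}
|\mathcal M|_\cH\lesssim(\sigma/\Lambda)^2|\beta|_\cH .
\end{equation}
Together with \eqref{eq:ubar}, this proves the first assertion.

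\smallskip\noindent\underline{Step (iii): terms of third order.}
Since $\E\langle DP(A),u\rangle=-\Var P(A)$,
\[
\cJ=\E V(A)-\tfrac12\Var P(A)+\int_0^1\E\langle\cR_\lambda,u\rangle\,d\lambda .
\]
By \eqref{eq:CO},
\[
\E\langle\cR_\lambda,u\rangle=\langle\mathcal M,\bar u\rangle-\int_0^1(1-t)\,\E\Tr\big[\partial_t\cR_\lambda\,P''(\beta+h_t)\big]dt .
\]
The first term is $\Ot(\cE)$ by \eqref{eq:ubar} and \eqref{eq:M}. Insert \eqref{eq:dR} in the second.

The term $P''(u)$ contributes zero. Indeed, the form $\Tr[P''(a)P''(a')]$ is translation invariant, so it does not pair $u$ with $\beta$. In its pairing with $h_t$, only the part of $u$ linear in $h$ survives the expectation, and the result is a $G$-invariant linear functional of $\beta$.

The term $I''\partial_tu$ contributes $O(\sigma^4\sss_4^4)$. There remain $I''$ and $P''(A+\lambda u)\partial_tu$. In their contributions, set $\beta$ and $u$ to zero in all arguments and replace $I''$ by its even part. By H\"older's inequality, \eqref{eq:P} and \eqref{eq:I}, the change is at most
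\[
C\big(\sigma^2(B+\|u\|_\infty)+\sigma^4/\Lambda\big)\sss_3^3\lesssim\cE .
\]
What is left is odd in $h$, and has expectation zero.

\smallskip\noindent\underline{Step (iv): the main terms.}
By $G$-invariance $\E P(A)=P(\beta)$. The chaos expansion gives
\[
\Var P(A)=|\bar u|_\cH^2+\tfrac12\|P''(\beta)\|_{(2)}^2+\Var P(h_1).
\]
By \eqref{eq:W} and Cauchy's estimate, $W_{\ge4}(A)=\Ot(\sigma^4|T|/\Lambda)$ and $W_3(A)-W_3(h_1)=\Ot(\sigma^2B|T|)$, while $\E W_3(h_1)=0$. In $\E S_{\ge5}(A)-S_{\ge5}(\beta)$ only terms with a positive even number of factors $h_1$ occur. So this difference is $g^2O((\sigma^2B+\sigma^4)|T|)$. Finally,
\begin{multline*}
\E[g^{-2}S_4(A)+W_2(A)]=g^{-2}S_4(\beta)+W_2(\beta)+\tfrac12\Tr\big(g^{-2}S_4''(\beta)\big)\\
+\E[g^{-2}S_4(h_1)+W_2(h_1)].
\end{multline*}
The quadratic terms add up to
\[
W_2(\beta)+\tfrac12\Tr\big(g^{-2}S_4''(\beta)\big)-\tfrac14\|P''(\beta)\|_{(2)}^2=\tfrac12\Pi(\beta),
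\]
and the constant terms to \eqref{eq:cT}.
\end{proof}

\subsection{The Debye mass}
The cutoff breaks gauge invariance. The next lemma shows that the magnetic field nevertheless acquires a negligible mass.

\begin{Lemma}\label{lem:debye}
For low $\beta$, $\ \Pi(\beta)=m_\kappa^2\|\beta_0\|_2^2+\Ot(\Lambda\|\beta\|_2^2)$.
\end{Lemma}

\begin{proof}
The symbol of $\Pi$ at a low momentum $q$ is a smooth local part plus gluon and ghost bubbles. The bubbles are averages over $k$ with $k$ and $k+q$ high. Their summands are $O(|k|^{-2})$, with $q$-derivative $O(|k|^{-3})$ for $|k|\ge C\Lambda$. The region $|k|\le C\Lambda$ contributes $O(\Lambda)$. So the symbol differs from its value at $q=0$ by $\Ot(\Lambda)$.

By $G$-invariance, that value is determined by the constant fields $\beta_\mu=b_\mu X$ with $b\in\mathbb R^4$, $X\in\g$. These are flat. On a Fourier mode $k$ and an eigenvector of $\ad X$ with eigenvalue $i\alpha$, put
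\[
\eta_\mu=e^{ik_\mu}-1,\qquad\xi_\mu=e^{ik_\mu}-e^{-ib_\mu\alpha},\qquad\mathsf J=\operatorname{diag}\big(\psi(ib_\mu\alpha)^{-1}\big).
\]
Then $S''[h,h]=|\xi\wedge\mathsf Jh|^2$ for $h\in\eta^\perp$, and $d^*D_\beta=\langle\eta,\mathsf J^{-1}\xi\rangle$. Completing a basis of $\eta^\perp$ by $\mathsf J^{-1}\xi$ gives
\[
{\det}_{\eta^\perp}S''=|\xi|^4\,|\det\mathsf J|^2\,|\langle\eta,\mathsf J^{-1}\xi\rangle|^2/|\eta|^2 .
\]
The last factors cancel the ghost determinant, and cancel $J$ except for $O(\Lambda^3|T|)$ low modes. So, apart from $\kappa\cL$ and a constant,
\[
\Gamma(\beta)=\sum_{k\text{ high}}\sum_\alpha\log|\xi|^2+O(\Lambda^3|T||X|^2).
\]
Since $\sum_\alpha\alpha^2=2N|X|^2$, the symbol at $q=0$ is $2N\int_k\partial_\mu\partial_\nu\log\hat k^2+\Ot(\Lambda)$. This integral vanishes by periodicity if $\mu$ or $\nu$ is spatial. For $\mu=\nu=0$, use
\begin{equation}\label{eq:matsubara}
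\prod_{k_0}\Big(4\sin^2\frac{k_0+\alpha}2+\hat\bk^2\Big)=2\cosh\tau E_\bk-2\cos\tau\alpha .
\end{equation}
It gives $2N\tau\int_\bk(\cosh\tau E_\bk-1)^{-1}=m^2$. Finally $\ell(e^X)=|X|^2/N+O(|X|^4)$, so the source adds $2\kappa\tau/N$.
\end{proof}

The error here is $\Ot(\Lambda B^2|T|)=\Ot(\delta\cN)$. By \eqref{eq:riemann}, replacing $c_T$ by $c(\Lambda)$ also costs $\Ot(\delta\cN)$.

\subsection{Integration of the low momenta}

\begin{proof}[Proof of Theorem \ref{thm:torus}]
Let $\beta=\pi_lA$ with $A\in\cD$. Let $\bar\beta$ be its mean and $\beta'=\beta-\bar\beta$. The plaquette logarithms of $e^\beta$ are
\[
X_{\mu\nu}=\nabla_\mu\beta_\nu-\nabla_\nu\beta_\mu+[\beta_\mu,\beta_\nu]+O(|\beta||\nabla\beta|+|\beta|^3),
\]
and $S(\beta)=\frac12\|X\|_2^2(1+\Ot(\delta))$. Using \eqref{eq:lowpart} and $\|\beta'\|_2\le CL\|\nabla\beta\|_2$, we get
\begin{equation}\label{eq:X}
\|X(\beta)-X(\bar\beta)-(d+\ad\theta\,\wedge)\beta'\|_2\lesssim\delta\|\nabla\beta\|_2 .
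\end{equation}
At a low momentum $k\ne0$, contract $(\eta+\ad\theta)\wedge\hat\beta$ with $\bar\eta/|\eta|$. Since $d^*\beta=0$, its norm is at least
\[
|\eta|^{-1}\sum_\mu|\eta_\mu|\big(|\eta_\mu|-\|\ad\theta_\mu\|\big)|\hat\beta|\ge\chi_k|\eta||\hat\beta|,\qquad\chi_k=\max\Big(c,1-\frac C{L|k|}\Big).
\]
As $X(\bar\beta)$ is constant, it follows that
\begin{equation}\label{eq:coercive}
S(\beta)\ge\tfrac12\sum_{k\ne0}\big(\chi_k^2-\Ot(\delta)\big)\hat k^2|\hat\beta(k)|^2,\qquad\sum_{k\ne0\text{ low}}|\log\chi_k|\le C\delta\cN .
\end{equation}

\smallskip\noindent\underline{Upper bound.}
For fixed $\beta$, enlarge the domain of the high field to the convex set $\|\beta+h\|_\infty\le\sigma$. Apply Lemma \ref{lem:var}(i), Proposition \ref{prop:high} and Lemma \ref{lem:debye}. Apart from the Gaussian normalization, the remaining integrand is at most
\begin{equation}\label{eq:eff}
\exp\Big(-g^{-2}S(\beta)-\tfrac12m_\kappa^2\|\beta_0\|_2^2-c(\Lambda)g^2|T|+\Ot\big(\delta(\cN+|\beta|_\cH^2)\big)\Big).
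\end{equation}
The constant modes contribute a power of $g$. By \eqref{eq:coercive}, the other low modes contribute, within $e^{\Ot(\delta\cN)}$, a Gaussian integral. In it $\beta_0$ has mass $gm_\kappa$ and the two transverse spatial components are massless. Collecting factors,
\begin{multline*}
\log\mathcal Z_\cD[1]\le3|T|\log\frac{(2\pi g^2)^{n/2}}{\vol G}-n\sum_{k\ne0}\log\hat k^2\\
-\frac n2\sum_{k\ne0\text{ low}}\log\Big(1+\frac{g^2m_\kappa^2}{\hat k^2}\Big)-c(\Lambda)g^2|T|+\Ot(\delta\cN).
\end{multline*}
The first sum is $|T|\int_k\log\hat k^2+O(\log L)$. To see this, write $\log x=\int_0^\infty(e^{-t}-e^{-tx})dt/t$ and split at $t=L^2$: for smaller $t$ the two heat traces differ by the exponentially small winding terms, and the range of larger $t$ contributes $O(1)$. The second sum differs from its integral by $\Ot(g^2L^2+1)=\Ot(\delta\cN)$. With Lemma \ref{lem:FP}, this is the upper bound in (i).

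\smallskip\noindent\underline{Lower bound.}
Restrict to $|\bar\beta|\le g^3$, $\|\beta'\|_\infty\lesssim g\Lambda^{1/2}$ and $|\beta|_\cH^2\le C\cN$. The last two conditions have probability at least $\frac12$ under the Gaussian just described. Note that $g\Lambda^{1/2}\ll\rho'$. By \eqref{eq:X} with $\theta=0$, we have $g^{-2}S(\beta)\le\frac12|\beta|_\cH^2+\Ot(\delta\cN)$.

For a segment $\Sigma$ of $s\le L$ sites, summing first over transverse momenta gives
\begin{equation}\label{eq:line}
\frac1{|T|}\sum_{k\ne0}\frac1{\hat k^2}\Big|\sum_{x\in\Sigma}e^{ikx}\Big|^2\lesssim s .
\end{equation}
With \eqref{eq:varu}, this shows that sums of $h_1+u-\bar u$ over $\Sigma$ are $\Ot(g\sqrt s)$ w.h.p. For $s\le r$, so are sums of $\beta+\bar u$, by \eqref{eq:ubar} and $r\Lambda\le1$. Since $g\ll\rho$, the field $\beta+h_1+u$ lies in $\cD_0$ w.h.p. Lemma \ref{lem:var}(ii) now gives \eqref{eq:eff} as a lower bound. The same Gaussian integral completes the proof of (i).

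\smallskip\noindent\underline{The tail bound.}
Let $f$ be a linear functional with $|f(A)|^2\le|f|^2(|A|_\cH^2+\|\bar A_0\|_2^2)$, where $\bar A_0$ is the mean of $A_0$. Repeat the upper bound with $e^f$ inserted. Lemma \ref{lem:var}(i) produces the additional exponent $f(\beta)+f(\bar u)+C|f|^2$. We absorb $f(\beta)+f(\bar u)$ into a fixed fraction of the Gaussian exponent, at a cost $C|f|^2+C\cN$. Thus
\[
\log\mathcal Z_\cD[e^f]\le p_\Lambda|T|+C|f|^2+\Ot(\cN).
\]
Rescaling $f$, the set $|f(A)|\ge t|f|$ has mass at most $\exp(p_\Lambda|T|+\Ot(\cN)-ct^2)$.

Let $f$ be a component of the sum of $A$ along $\gamma$. It vanishes on spatial constant fields, and \eqref{eq:line} gives $|f|\lesssim g\sqrt s+sL^{-3/2}$. For $r=1$ we have $\sigma\lesssim1/L$, so
\[
w(\gamma)\le\Big|\sum_\gamma A\Big|+\Ot(s^2L^{-2}).
\]
On the event in (ii), some component therefore satisfies $|f(A)|\ge\cN|f|/\Ot(1)$. As $\cN\gg1$, this proves (ii).
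\end{proof}

\section{Exact Asymptotics vs.\ Resummed Perturbation Theory}\label{sec:exact}

Lemma \ref{lem:tori} and Theorem \ref{thm:torus}(i) give, for admissible parameters,
\begin{equation}\label{eq:link}
p\ge p_\Lambda-\Ot(\delta\Lambda^3),\qquad\text{and}\qquad p\le p_\Lambda+\Ot(\delta\Lambda^3)\ \text{ if }\ \PP(\cG)\ge\tfrac12 .
\end{equation}
It remains to verify $\cG$ on blocks much larger than $1/g$. The first step is to show that the Polyakov loop lies near the center. This comes from the one-loop potential of \cite{GPY,Wei},
\[
\mathcal V(\Omega)=\frac1\tau\sum_{i\ne j}\int_\bk\log\frac{\cosh\tau E_\bk-\cos(\vartheta_i-\vartheta_j)}{\cosh\tau E_\bk-1},
\]
where $e^{i\vartheta_j}$ are the eigenvalues of $\Omega$. Clearly $\mathcal V\ge c\,\ell$, and $\ell$ is comparable to $\dist(\Omega,Z(G))^2$. We choose $\kappa_0$ so small that $m_\kappa^2\ge m^2/2$ and $\mathcal V+\kappa\ell/\tau\ge c\dist(\Omega,Z(G))^2$.

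\begin{Lemma}\label{lem:base}
$\dist(\Omega_x,Z(G))\prec g^{1/30}$.
\end{Lemma}

\begin{proof}
Let $L$ be a power of two comparable to $g^{-1/10}$. Let $F$ be the event that $|1-U_p|\le gL$ for all plaquettes in $Q$. It holds w.h.p.\ by \eqref{eq:plaq}. Let $T$ have sides in $\{2L,4L\}$. We claim that the integral defining $Z_T[F]$, with the Polyakov loop at the origin fixed at $\Omega$, is at most
\begin{equation}\label{eq:base}
\exp\Big(|T|\big(p_0(g)-\mathcal V(\Omega)-\kappa\ell(\Omega)/\tau\big)+\Ot(L^2)\Big).
\end{equation}

Drop the plaquettes that wrap around the spatial circles, which increases the integrand. In each time slice of the resulting box, set the links of a comb tree equal to $1$, including all links in direction $3$. Make the temporal links at the origin equal to a fixed root $e^\vartheta$ of $\Omega$. Every link then differs from the flat connection $U_0=e^\vartheta$, $U_i=1$ by a factor $e^a$ with $|a|\le CgL^2$.

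Replacing $g^{-2}S$ by its quadratic part costs $O(gL^9)=O(1)$. So does freezing all Polyakov loops in $\cL$ at $\Omega$, and so does adding the term $\frac12g^{-2}L^{-7}\|a\|_2^2$. We obtain a Gaussian integral whose quadratic form, without the factor $g^{-2}$, has spectrum in $[L^{-7},C]$. This form agrees with the periodic one on fields with $a_3=0$, outside a subspace of dimension $O(L^2)$. By interlacing, the logarithms of the two determinants differ by $\Ot(L^2)$.

The periodic form has eigenvalues $|\xi|^2$, $|\xi|^2$, $|\xi_3|^2$, each increased by $L^{-7}$. Here $\xi$ is as in Lemma \ref{lem:debye}, for the field $\beta_0=\vartheta$. Replace sums by integrals and remove the term $L^{-7}$, at a cost $\Ot(L^2)$. Since $\int_k\log|\xi_3|^2=0$, formula \eqref{eq:matsubara} gives \eqref{eq:base}.

The parameters $r=1$, $\rho=g^{19/20}$, $\Lambda=L^{-1/2}$ are admissible, and $\cG\subset F$. So \eqref{eq:link} gives $p\ge p_0(g)-\Ot(1/L)$. By Lemma \ref{lem:tori}(i) and \eqref{eq:base},
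\[
\PP\big(F,\ \dist(\Omega_0,Z(G))\ge L^{-1/3}\big)^8\le\exp\big(-cL^{7/3}+\Ot(L^2)\big).\qedhere
\]
\end{proof}

\begin{Proposition}\label{prop:apriori}
Let $r$ be a power of two comparable to $g^{-1/2}$. Every rectangle, and every helix of size at most $r$, satisfies $w(\gamma)\prec g(\sqrt s+s/\sqrt r)$, where $s$ is its size.
\end{Proposition}

\begin{proof}
Suppose that $\dist(\Omega_x,Z(G))\prec g^\zeta$ with $0<\zeta\le1$. For small $\epsilon>0$, use the admissible parameters
\[
r=1,\qquad\rho=g^{\zeta-\epsilon},\qquad L\asymp g^{2\epsilon-\zeta},\qquad\Lambda=g^{-\epsilon}/L .
\]
Then $\cN=g^{-3\epsilon}$, and $\cG$ holds w.h.p.\ by Corollary \ref{cor:loops}. Apply Lemma \ref{lem:tori}(i) to the intersection of $\cG$ with the event in Theorem \ref{thm:torus}(ii), and bound $p$ from below by \eqref{eq:link}. The intersection has probability at most $\exp(-c\cN^{3/2})$. Since $\epsilon$ is arbitrary, loops of size $s\le Cg^{-\zeta/2}$ satisfy
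\begin{equation}\label{eq:boot}
w(\gamma)\prec g\sqrt s+sg^{3\zeta/2}+s^2g^{2\zeta}.
\end{equation}
A Polyakov loop is a helix of size $1$. So \eqref{eq:boot} improves $\zeta$ to $\min(1,3\zeta/2)$. Starting from Lemma \ref{lem:base}, we reach $\zeta=1$ in finitely many steps. One more application gives $w(\gamma)\prec g\sqrt s$ for $s\le Cg^{-1/2}$.

Now let $r\asymp g^{-1/2}$ as in the statement. For $t\le r\le s$, Corollary \ref{cor:loops} and subadditivity give $w(s,t)\prec\sqrt{s/r}\,g\sqrt r=g\sqrt s$. For $r\le t\le s$, a second application gives $w(s,t)\prec\sqrt{t/r}\,g\sqrt s\le gs/\sqrt r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Put $\epsilon=10^{-3}$ and take
\[
r\asymp g^{-1/2},\qquad\rho=g^{1-\epsilon},\qquad L\asymp g^{-9/8},\qquad\tfrac12g^{31/32}\le\Lambda\le g^{31/32}.
\]
These parameters are admissible, and $\cG$ holds w.h.p.\ by Proposition \ref{prop:apriori}. Here $\delta\le Cg^{1/8-4\epsilon}$, so $\delta\Lambda^3\le Cg^{3+1/32-4\epsilon}$. Thus \eqref{eq:link} gives $p=p_\Lambda+O(g^{3+1/40})$. For $M\le\Lambda$,
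\[
\int_{\bk\ \mathrm{low}}\log\Big(1+\frac{M^2}{\hat\bk^2}\Big)=M^2\int_{\bk\ \mathrm{low}}\frac1{\hat\bk^2}-\frac{M^3}{6\pi}+O(M^4/\Lambda).
\]
Put $\tilde c(\Lambda)=c(\Lambda)+\frac{nm_\kappa^2}{2\tau}\int_{\bk\ \mathrm{low}}\hat\bk^{-2}$. Then
\begin{equation}\label{eq:final}
p=p_0(g)-\tilde c(\Lambda)g^2+\frac{n\,m_\kappa^3}{12\pi\tau}g^3+O(g^{3+1/40}).
\end{equation}
The left side does not depend on $\Lambda$, and $\tilde c$ does not depend on $g$. Comparing the two extreme choices of $\Lambda$ gives
\[
|\tilde c(\Lambda)-\tilde c(\Lambda/2)|\le C\Lambda^{(32/31)(41/40)}
\]
for all small $\Lambda$. Sum this over $\Lambda,\Lambda/2,\dots$ and use \eqref{eq:riemann}. We get $\tilde c(\Lambda)=-p_2+O(g^{1+1/40})$. So \eqref{eq:final} holds with $-\tilde c(\Lambda)$ replaced by $p_2$, uniformly in $|\kappa|\le\kappa_0$. The case $\kappa=0$ is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
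The pressure is convex in $(g^{-2},\kappa)$, and every translation-invariant Gibbs state defines a tangent to it \cite{Isr}. In particular $-\langle\ell(\Omega_x)\rangle/\tau$ lies between the left and right difference quotients of $p$ at $\kappa=0$.

The source enters \eqref{eq:cT} only through $W_2$, and the static temporal propagator is $g^2/\hat\bk^2$. Hence $p_2(\kappa)=p_2(0)-\kappa nC_3/N$. Also $\partial_\kappa m_\kappa^3=3m\tau/N$ at $\kappa=0$. Taking difference quotients with $\kappa=\pm g^{1/80}$ proves (i).

If $\mathsf e$ is the expected action per site, then $dp/dg=2g^{-3}\mathsf e$ for almost every $g$. An expansion as in (ii) would integrate to
\[
p=b_0g^{-2}+b_1\log g+b_2+b_3g^2+o(g^3).
\]
This contradicts Theorem \ref{thm1}, since $m>0$.
\end{proof}

\section{Discussion and Further Directions}

We list three problems that the argument leaves open.

\medskip\noindent\emph{1. Reach the magnetic scale.} Resummed perturbation theory is expected to be correct through order $g^5$, and to fail at order $g^6$, where the confining three-dimensional theory enters \cite{Lin,BN}. Lemma \ref{lem:tori} would reduce the first statement to tori of side nearly $g^{-2}$. What is missing is a version of Proposition \ref{prop:high} that can be iterated. The exponent $1/40$ has no significance.

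\medskip\noindent\emph{2. Let the number of time slices grow.} Our constants depend on $\tau$. The continuum limit at fixed temperature requires $\log\tau$ of order $g^{-2}$, and so contains the ultraviolet problem of four-dimensional Yang--Mills theory.

\medskip\noindent\emph{3. Other groups and quarks.} We used the center of $SU(N)$ to move the spatial holonomies into $\mathcal T$, where the Faddeev--Popov operator is positive. Other groups need a substitute for this step. Quarks in the fundamental representation break the center symmetry and raise the same issue.

\appendix
\section{Gaussian Integrals}

Let $\cH$ be a finite-dimensional Euclidean space with standard Gaussian measure $\mu_0$. Let $h_t$ be Brownian motion in $\cH$, let $\E_t$ be conditional expectation at time $t$, and let $\partial_t$ be the Malliavin derivative. For polynomial functionals, the Clark--Ocone formula \cite{Nua} gives
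\begin{equation}\label{eq:CO}
\operatorname{Cov}(F,F')=\int_0^1\E\langle\partial_tF,\E_t\partial_tF'\rangle\,dt,\qquad\Var F\le\int_0^1\E|\partial_tF|^2dt .
\end{equation}
By hypercontractivity, a polynomial of bounded degree is w.h.p.\ within $\Ot(1)$ standard deviations of its mean.

We also use two facts about relative entropy \cite{Leh}. If $v$ is an adapted drift, the law $\mu$ of $h_1+\int_0^1v_tdt$ satisfies $H(\mu|\mu_0)\le\frac12\E\int|v_t|^2dt$. Conversely, every $\mu$ of finite entropy arises in this way, with equality, on a suitable filtered space.

\begin{Lemma}\label{lem:var}
Let $V,P$ be real polynomials on $\cH$. Put
\begin{gather*}
v_t=-\E_tDP(h_1),\qquad u=\int_0^1v_t\,dt,\qquad y=h_1+u,\\
\cJ=\E V(y)+\tfrac12\Var P(h_1),\qquad\cR=DV(y)-DP(h_1).
\end{gather*}
\begin{enumerate}
\item[(i)] Let $\cK$ be a compact convex set on which $V''\ge-\frac12$. For $f\in\cH$,
\[
\log\int_\cK e^{\langle f,x\rangle-V(x)}d\mu_0\le-\cJ+\langle f,\E u\rangle+2|f|^2+2\E|\cR|^2+\E\Upsilon(y),
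\]
where $\Upsilon(y)=\sup_{x\in\cK}\big(V(y)+\langle DV(y),x-y\rangle-\frac14|x-y|^2-V(x)\big)_+$ vanishes for $y\in\cK$.
\item[(ii)] Let $\cK_0$ be a bounded set with $\pi=\PP(y\in\cK_0)>0$. Then
\[
\pi\log\int_{\cK_0}e^{-V}d\mu_0\ge-\cJ-\log2+\E[V(y);\,y\notin\cK_0].
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
By \eqref{eq:CO}, $\Var P(h_1)=\E\int|v_t|^2dt$. For (i), realize the normalized measure on $\cK$ as the law of $x=h_1+\int(v_t+w_t)dt$, with equality in the entropy bound. The negative of the left side of (i) is
\[
\E\Big[V(x)-\langle f,x\rangle+\tfrac12\int|v_t+w_t|^2dt\Big].
\]
Use the definition of $\Upsilon$, the bound $|x-y|^2\le\int|w_t|^2dt$, and $\E\langle v_t,w_t\rangle=-\E\langle DP(h_1),w_t\rangle$. The expression is at least
\[
\cJ-\langle f,\E u\rangle-\E\Upsilon(y)+\E\int\big(\langle\cR-f,w_t\rangle+\tfrac14|w_t|^2\big)dt .
\]
The last term is at least $-\E|\cR-f|^2$, which proves (i).

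For (ii), let $\mu$ be the law of $y$ and let $\mu'$ be $\mu$ conditioned on $\cK_0$. Then $\pi H(\mu'|\mu_0)\le H(\mu|\mu_0)+\log2$. Combine this with Jensen's inequality $\log\int_{\cK_0}e^{-V}d\mu_0\ge-\int Vd\mu'-H(\mu'|\mu_0)$.
\end{proof}

In Section \ref{sec:pert}, $y$ lies in $\cK$ or $\cK_0$ with high probability, while all coefficients, dimensions and diameters are bounded by powers of $1/g$. So $\E\Upsilon(y)$, the last term in (ii), and the effect of the factor $\pi$ are all $O(1)$.

\end{document}
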